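\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\Nb}{\overline{N}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title[Moving targets without $\e$]{The second main theorem for moving targets without $\e$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it AMS classification}: 30D35, 14G05, 30C62}

\begin{document}

\begin{abstract}
We prove the truncated second main theorem for $q$ moving targets with the exact coefficient $q-2$ and a logarithmic error term. The same argument shows that Vojta's height inequality for curves over complex function fields holds with $\e=0$. The proof counts the tangencies of a curve with an extension of the holomorphic motion formed by the targets.
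\end{abstract}

\maketitle

\section*{Introduction}

The second main theorem bounds the growth of a meromorphic function $f$ by the number of points where it takes one of $q$ given values $a_1,\dots,a_q$. Nevanlinna \cite{ne} asked what becomes of it when the $a_j$ are themselves meromorphic functions, and settled the case $q=3$. Osgood \cite{os} and Steinmetz \cite{st} treated all $q$, counting the points with multiplicity. Yamanoi \cite{y1} then removed the multiplicities: for every $\e>0$, outside an exceptional set of radii,
$$(q-2-\e)\,T(r,f)\leq \sum_{j=1}^q \Nb(r,f=a_j)+C(q,\e)\sum_{j=1}^q T(r,a_j)+o(T(r,f)).$$

Three targets can be made constant by a M\"obius change of coordinate. Four cannot in general, and the classical argument based on the derivative of $f$ breaks down. The known ways around this difficulty all cost an $\e$.

\medskip

We show that this loss is not necessary (Theorem \ref{thm_smt}, which also covers the unit disc and algebroid functions).

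\begin{theo}\label{theo1}
Let $f,a_1,\dots,a_q$ be distinct meromorphic functions on $\cc$, with $q\geq3$. For $r$ outside a set of finite length,
$$(q-2)\,T(r,f)\leq \sum_{j=1}^q \Nb(r,f=a_j)+C_q\sum_{j=1}^q T(r,a_j)+O\big(\log r+\log^+T(r,f)\big),$$
where $C_q$ depends only on $q$.
\end{theo}

This cannot be obtained by letting $\e\to0$ in Yamanoi's inequality, since $C(q,\e)$ is not known to stay bounded. For instance, when the targets are rational and $f$ has finite order, the error drops from $o(T(r,f))$ to $O(\log r)$.

The theorem has an algebraic counterpart (Corollary \ref{cor_vojta}).

\begin{theo}\label{theo2}
Let $\pi:X\to B$ be a fibration of a smooth complex projective surface over a smooth curve, and let $D$ be a reduced divisor on $X$. There is a constant $c$ with the following property. If $Y$ is a compact Riemann surface and $x:Y\to X$ is a holomorphic map whose image lies neither in $D$ nor in a fibre, then
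$$\deg x^*(K_X+D)\leq 2g(Y)-2+\#\,x^{-1}(D)+c\,\deg(\pi\circ x).$$
\end{theo}

Vojta conjectured this inequality with a factor $1+\e$ and a constant depending on $\e$. For $D=0$ he proved it with the factor $2+\e$ \cite{vo}. The conjecture, also called the strong $abc$ conjecture over function fields, was proved independently by McQuillan and Yamanoi; see \cite{y1} and the Bourbaki report \cite{ga}. Over number fields the $\e$ cannot be dropped \cite{stt}. To our knowledge the following question had remained open, and Theorem \ref{theo2} answers it affirmatively:

{\em Does Vojta's inequality hold with $\e=0$ for every curve over a complex function field?}

\medskip

Bounds free of $\e$ were known in special situations:
\begin{itemize}
\item[-] When the family $(X,D)$ is constant, the inequality is the Riemann--Hurwitz formula.
\item[-] When $D=0$ and the fibres are all smooth of genus at least 2, it follows from the Milnor--Wood inequality; see Morita \cite{mo}, Bowden \cite{bo} and Baykur--Korkmaz--Monden \cite{bkm}.
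\item[-] On elliptic surfaces, which correspond to four targets, Ulmer--Urz\'ua \cite{uu} and Corvaja--Demeio--Masser--Zannier \cite{cdmz} obtain bounds independent of the height by counting the tangencies of a section with the Betti foliation.
\end{itemize}

We also count tangencies, but in general no foliation is given in advance. To produce one we use an idea of Dujardin \cite{du}. In order to approximate functions on a lamination by holomorphic graphs, he extends the lamination by S{\l}odkowski's theorem and smooths it by convolving its Beltrami coefficient, which keeps the leaves holomorphic. He then observes that a holomorphic curve projects along the leaves by a quasiregular map, with a dilatation that does not depend on the smoothing.

Applied to the motion of the targets and to the graph of $f$, this yields a substitute for $f'$ that satisfies the Cauchy--Riemann equation up to a term of order zero. The extension has monodromy, so we average its branches. The averaging does harm only where $f$ moves no faster than the targets, and that region costs no more than the hyperbolic area of the base. Holomorphic motions were already used in this subject by Yamanoi \cite{y2}, who combines them with Ahlfors' theory of covering surfaces. We do not use that theory.


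\section{Holomorphic motions and heights}

\subsection{Holomorphic motions}\label{subs_motion}
A holomorphic motion of a set $A\subset\cc$ is a family of injections $H_t:A\to\cc$, $t\in\dd$, such that $H_0=\mathrm{id}$ and $t\mapsto H_t(\alpha)$ is holomorphic for each $\alpha$. The graphs of these functions are the {\sl leaves}. We use the following facts.

\begin{itemize}
\item[(M1)] Every holomorphic motion of a subset of $\cc$ extends to a holomorphic motion of $\cc$ \cite{sl}.
\item[(M2)] A holomorphic motion of $\cc$ is continuous in $(t,\alpha)$, and each $H_t$ is a quasiconformal homeomorphism of $\cc$. Its Beltrami coefficient $\mu_t\in L^\infty(\cc)$ depends holomorphically on $t$, and $\|\mu_t\|_\infty\leq\abs t$ \cite{mss,br}.
\item[(M3)] Conversely, given such a family $\mu_t$, the solutions of the Beltrami equation fixing $0$ and $1$ form a holomorphic motion \cite{ab}. If $\mu$ is $C^\infty$ in $(t,\alpha)$, then so is $H$, and the $H_t$ are diffeomorphisms \cite{es}.
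\item[(M4)] If Beltrami coefficients bounded by some $k<1$ converge almost everywhere, the solutions fixing $0$ and $1$ converge locally uniformly \cite{aim}.
\end{itemize}
The {\sl velocity} of a motion of $\cc$ is the continuous function $v$ on $\dd\times\cc$ defined by $v(t,H_t(\alpha))=\partial_tH_t(\alpha)$.

Poincar\'e metrics have curvature $-1$. Near a puncture $y=0$ their density is comparable to $1/(\abs y\log(1/\abs y))$. Hence the density $\lambda_{01}$ of $\cc\setminus\{0,1\}$ satisfies, for some absolute constant $c_0>0$,
\begin{equation}\label{eq_01}
\lambda_{01}(g)\geq \frac{c_0}{\abs g\,(1+\abs{\log\abs g})},
\end{equation}
and the reverse inequality holds, with another constant, when $\abs{g-1}\geq1/2$.

\subsection{Moving targets}\label{subs_targets}
From now on $C$ denotes a constant depending only on $q$, and $\asymp$ means comparable up to such constants. We put $d^cu=u_x\,dy-u_y\,dx$, so that $dd^cu=\Delta u\,dx\wedge dy$. We write $\omega$ for the Fubini--Study form giving area 1 to lines.

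The data are as follows. The map $p:Y\to B$ is a nonconstant holomorphic map of connected Riemann surfaces, with ramification divisor $R$. The targets $a_1,\dots,a_q$, $q\geq 3$, are distinct holomorphic maps $B\to\pp^1$, which we also view as maps on $Y$. The holomorphic map $f:Y\to\pp^1$ is distinct from all of them.

We fix a closed discrete set $Z\subset B$ which contains every point where two targets meet, and such that $B\setminus Z$ is hyperbolic. Let $\Omega$ be the area form of its Poincar\'e metric. Let $\rho$ be the density of this metric, or of its pull-back to $Y$, in a local coordinate. Finally, let $E$ be the set of points of $Y\setminus p^{-1}(Z)$ where $f$ meets a target.

The targets are {\sl normalized} if $a_1=0$, $a_2=1$ and $a_q=\infty$. In that case we set
$$b_j=\frac1{f-a_j}\quad(j<q),\qquad b_q=0,\qquad \Phi=[b_1:\dots:b_{q-1}]:Y\to\pp^{q-2}.$$
These are Kapranov's coordinates \cite{ka} for the configuration $(a_1,\dots,a_q,f)$. For each ordered triple $I=(i,j,k)$ of distinct indices, the cross-ratio
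$$g_I=\frac{b_i-b_j}{b_i-b_k}$$
is meromorphic on $Y$ and omits $0,1,\infty$ outside $E\cup p^{-1}(Z)$. We put
$$m=\max_I\lambda_{01}(g_I)\abs{g_I'},\qquad L=\max_I\abs{\log\abs{g_I}}.$$
Note that $m/\rho$ does not depend on the coordinate. Both theorems come from the following inequality, which is proved in Section \ref{sec_ineq}.

\begin{thm}\label{thm_ineq}
Assume that the targets are normalized. There exist a function $U$ and a real $1$-form $\beta$ on $Y$ such that, in the sense of currents,
\begin{equation}\label{eq_main}
2\pi\,\Phi^*\omega\leq 2\pi\big([E]+R\big)+C\,p^*\Omega+dd^cU+d\beta,
\end{equation}
with
\begin{equation}\label{eq_bounds}
\abs\beta\leq C\rho,\qquad 0\leq U\leq \log^+(m/\rho)+\log(1+L)+C.
\end{equation}
The function $U$ is continuous outside a discrete set, where it has at most logarithmic poles.
\end{thm}

To return from $\Phi$ to $f$, let $\hgt$ denote the degree of a map from $Y$ to a projective space when $Y$ is compact, and its characteristic function in the setting of \S\ref{subs_smt}. In the second case, inequalities between heights hold up to bounded terms. Heights add under Segre products and do not increase under linear projections. So if $M$ is a matrix of meromorphic functions and $F$ is a map to a projective space, with $MF\not\equiv0$, then $\hgt(MF)\leq\hgt(M)+\hgt(F)$.

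\begin{lem}\label{lem_height}
The targets can be normalized without changing $E$, and in such a way that $\hgt(f)$ and each $\hgt(a_j)$ change by at most $C\sum_i\hgt(a_i)$. For normalized targets,
$$(q-2)\hgt(f)\leq\hgt(\Phi)+C\sum_j\hgt(a_j).$$
\end{lem}

\begin{proof}
Use the M\"obius transformation that sends $a_1,a_2,a_q$ to $0,1,\infty$. It is invertible at every point outside $Z$, and both it and its inverse have height at most $C\sum\hgt(a_i)$. This gives the first assertion. For $0\leq k\leq q-2$, partial fractions give
$$\frac{f^k}{\prod_{j<q}(f-a_j)}=\sum_{j<q}\frac{a_j^k}{\prod_{i<q,\,i\neq j}(a_j-a_i)}\;b_j.$$
Hence $[1:f^{q-2}]=M\Phi$, with $\hgt(M)\leq C\sum\hgt(a_j)$.
\end{proof}

\subsection{Function fields}
The next statement is the algebraic inequality of \cite{y1} with $\e=0$.

\begin{thm}\label{thm_alg}
If $Y$ and $B$ are compact, then
$$(q-2)\deg f\leq \#\{f=a_j\text{ for some }j\}+\deg R+C\deg p\,\Big(\sum_j\deg_Ba_j+g(B)+1\Big).$$
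\end{thm}

\begin{proof}
Take for $Z$ the points where two targets meet, together with three more points. Then $\#Z\leq C\sum\deg_Ba_j+3$, and $\int_B\Omega=2\pi(2g(B)-2+\#Z)$. Normalize the targets and integrate \eqref{eq_main} over $Y$. The two exact terms disappear, so
$$\deg\Phi\leq\#E+\deg R+C\deg p\,\big(2g(B)-2+\#Z\big).$$
Lemma \ref{lem_height} concludes the proof.
\end{proof}

\begin{cor}\label{cor_vojta}
Theorem \ref{theo2} holds.
\end{cor}

\begin{proof}
We use the standard reduction to the projective line (see \cite{y1,ga}), and check that it loses nothing. Put $p=\pi\circ x$ and $d=\deg p$. The constants implied in $O(d)$ do not depend on $Y$ or $x$.

If $V$ is a divisor supported in fibres, then $\deg x^*V$ and $\#x^{-1}(\operatorname{supp}V)$ are $O(d)$. We may therefore blow up $X$ and discard the vertical components of $D$. So we assume that $D$ is horizontal and that there is a morphism $\phi:X\to\pp^1$ which is nonconstant on the generic fibre.

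Over the field $\cc(B)$, choose a reduced divisor $A$ of degree $q\geq3$ on $\pp^1$ that contains $\phi(D)$ and the branch values of $\phi$. Let $D+D_1$ be the reduced horizontal divisor whose support on the generic fibre is $\phi^{-1}(A)$. By the Riemann--Hurwitz formula, $K_X+D+D_1$ and $\phi^*\mathcal O(q-2)$ are linearly equivalent on the generic fibre. With $f=\phi\circ x$, this gives
\begin{equation}\label{eq_RH}
\deg x^*(K_X+D)=(q-2)\deg f-\deg x^*D_1+O(d).
\end{equation}
If $x(Y)\subset D_1$, then $x$ covers one of finitely many fixed curves. The left-hand side is then $O(d)$, and there is nothing to prove.

Otherwise, fix a finite cover $B'\to B$ over which $A$ splits into sections $a_1,\dots,a_q$. Let $Y'$ be the normalization of a component of $Y\times_BB'$. Its degree over $B'$ is at most $d$. Outside finitely many fibres, which do not depend on $x$, three things hold: the map $Y'\to Y$ is unramified, the ramification divisor of $Y'\to B'$ is the pull-back of $R$, and $f$ meets a target only above $x^{-1}(D+D_1)$. Apply Theorem \ref{thm_alg} to $Y'\to B'$ and divide by the degree of $Y'\to Y$. We obtain
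$$(q-2)\deg f\leq\#x^{-1}(D)+\deg x^*D_1+\deg R+O(d).$$
Since $\deg R=2g(Y)-2+O(d)$, the result follows from \eqref{eq_RH}.
\end{proof}

Here is a consequence for which the exact coefficient matters.

\begin{cor}
Let $F$ be a fibre of $\pi:X\to B$. There is a constant $c$ such that every irreducible curve $\Gamma\subset X$ not contained in a fibre, of arithmetic genus $p_a$ and geometric genus $g$, satisfies
$$\Gamma^2\geq 2(p_a-g)-c\,F\cdot\Gamma.$$
\end{cor}

\begin{proof}
Theorem \ref{theo2} with $D=0$ gives $K_X\cdot\Gamma\leq2g-2+c\,F\cdot\Gamma$. Adjunction gives $K_X\cdot\Gamma+\Gamma^2=2p_a-2$.
\end{proof}

\subsection{Value distribution}\label{subs_smt}
Suppose now that $p$ is proper, and that $z$ is a proper nonconstant holomorphic map from $B$ to $\cc$ or to $\dd$. Let $R_B$ be its ramification divisor. We also regard $z$ as a function on $Y$, of degree $n$, and we take all densities with respect to $\abs{dz}$.

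For $r>1/2$ put $G_r=\log^+\big(r/\max(\abs z,1/2)\big)$. For a measure $\nu$ and a function $u$ on $Y$, set
$$N(r,\nu)=\frac1n\int G_r\,d\nu,\qquad M(r,u)=\frac1{2\pi n}\int_{\abs z=r}u\;d\arg z .$$
The same definitions on $B$ are compatible with pull-back. Up to bounded terms, $T(r,\Phi)=N(r,\Phi^*\omega)$ and $\Nb(r,E)=N(r,[E])$ are the usual functions of Nevanlinna theory \cite{nw}. Jensen's formula reads $N(r,dd^cu)=2\pi M(r,u)-2\pi M(1/2,u)$.

Put $\gamma(r)=r$ in the plane and $\gamma(r)=1/(1-r)$ in the disc. ``For most $r$'' means for $r$ close to $\infty$ (resp. to $1$) and outside a set of finite measure for $dr$ (resp. for $dr/(1-r)$).

\begin{thm}\label{thm_smt}
Let $Q(r)=\sum_jT(r,a_j)+N(r,R_B)$. For most $r$,
$$(q-2)\,T(r,f)\leq\sum_j\Nb(r,f=a_j)+N(r,R)+C\,Q(r)+S(r),$$
where $S(r)=O\big(\log\gamma(r)+\log^+T(r,f)+\log^+N(r,R)\big)$.
\end{thm}

Theorem \ref{theo1} is the case $Y=B=\cc$. We first recall the classical curvature estimate, in the form we need.

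\begin{lem}\label{lem_calc}
Let $W$ be $B$ or $Y$, and let $R_W$ be the ramification divisor of $z$ on $W$. Let $F\subset W$ be a closed discrete set containing $z^{-1}\{0,1/4\}$. Let $\varrho$ and $\Omega_F$ be the density and the area form of the Poincar\'e metric of $W\setminus F$. Put
$$\Theta(r)=N(r,\Omega_F),\qquad A(r)=r\,\Theta'(r),\qquad P(r)=\Nb(r,F)+N(r,R_W).$$
Then for most $r$,
$$\Theta\leq4\pi P+O(\log\gamma),\qquad \log^+A+\log^+M(r,\varrho^2)=O(\log\gamma+\log^+P).$$
\end{lem}

\begin{proof}
If $\varphi\geq0$ is nondecreasing, the set where $\varphi'>\gamma(1+\varphi)^2$ has measure at most 1 for $\gamma\,dr$. Apply this to $\Theta$ and to $A$, noting that $A'=2\pi rM(r,\varrho^2)$. For most $r$ we get
$$\log^+A+\log^+M(r,\varrho^2)=O(\log\gamma+\log^+\Theta).$$
Next, $dd^c\log\varrho=\Omega_F-2\pi([F]+R_W)$. Jensen's formula and the concavity of the logarithm give
$$\Theta\leq2\pi P+\pi\log^+M(r,\varrho^2)+O(1)\leq2\pi P+\Theta/2+O(\log\gamma).$$
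Both estimates follow.
\end{proof}

\noindent{\em Proof of Theorem \ref{thm_smt}.}
Take for $Z$ the points where two targets meet, together with $z^{-1}\{0,1/4\}$. By the first main theorem, $\Nb(r,Z)\leq CQ+O(\log\gamma)$. By Lemma \ref{lem_height} we may normalize the targets, and it suffices to bound $T(r,\Phi)$.

Test \eqref{eq_main} against $G_r$. This is allowed, after smoothing $G_r$ radially, because $\beta\in L^2_{loc}$ and $M(r,U)$ is continuous in $r$. Let $\Theta$ and $A$ be as in Lemma \ref{lem_calc} for $W=B$ and $F=Z$. Then
$$T(r,\Phi)\leq\Nb(r,E)+N(r,R)+C\,\Theta+C\,J+M(r,U),\qquad J=\frac1n\int_{1/2<\abs z<r}\frac{\rho}{\abs z}\,dx\,dy.$$
We bound the last three terms for most $r$.

First, the lemma gives $\Theta\leq CQ+O(\log\gamma)$.

Second, for any $\eta>0$ we have
$$\frac\rho{\abs z}\leq\rho^2(G_r+\eta)+\frac1{\abs z^2(G_r+\eta)}.$$
Taking $\eta=1/(1+A)$ and integrating, we find
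$$J\leq\Theta+1+2\pi\log\big(1+(1+A)\log2r\big)\leq CQ+O(\log\gamma).$$

Third, by \eqref{eq_bounds},
$$M(r,U)\leq M(r,\log^+m)+M\big(r,\log^+(1/\rho)\big)+\log\big(1+M(r,L)\big)+C.$$
The Schwarz lemma gives $\rho\geq4\lambda_{01}(4z)$, so the second term is $O(\log\gamma)$. It also gives $m\leq\varrho$, where $\varrho$ is the Poincar\'e density of $Y\setminus(E\cup p^{-1}(Z))$. Hence the first term is at most $\frac12\log(1+M(r,\varrho^2))$, to which Lemma \ref{lem_calc} applies with $W=Y$ and $R_Y=R+p^*R_B$. By the first main theorem, $\Nb(r,E)$ and $M(r,L)$ are at most $C(T(r,f)+Q)+O(1)$. Altogether,
$$M(r,U)\leq S(r)+O(\log^+Q)\leq S(r)+Q,$$
after enlarging the constant implied in $S$. \hfill$\square$


\section{The curvature inequality}\label{sec_ineq}

\subsection{Cross-ratios}
The targets are now normalized. Let $Y^\circ$ be the complement in $Y$ of $E$, of $p^{-1}(Z)$ and of the support of $R$. On $Y^\circ$ we use a local coordinate $z$ coming from $B$. There $b_1,\dots,b_q$ are holomorphic and take distinct values at each point.

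Let $\hat g_I(z,w)$ be the function obtained from $g_I$ by replacing $f$ with a free variable $w$. It is a M\"obius function of $w$ sending $\{a_i,a_j,a_k\}$ onto $\{0,1,\infty\}$. At $w=f$ we have $\partial_w\hat g_I=g_I\,(b_k-b_j)$. Thus
$$\lambda_I=\lambda_{01}(g_I)\abs{g_I}\abs{b_j-b_k}$$
is the Poincar\'e density of $\pp^1\setminus\{a_i,a_j,a_k\}$ at the point $f$. In particular it does not depend on the ordering of $I$.

We need an explicit model for $\max_I\lambda_I$, in the spirit of \cite{bp,gl}. Let $d_I^+$ and $d_I^-$ be the lengths of the longest and shortest sides of the triangle $b_ib_jb_k$, and let $d^\pm=\max_Id_I^\pm$. Put
$$h=\Big(\sum_{j<q}\abs{b_j}^2\Big)^{1/2},\qquad\Lambda=1+\log\frac{d^+}{d^-},\qquad\lambda=\frac h\Lambda .$$
Since $b_q=0$, we have $h\asymp d^+$. Moreover $dd^c\log h=2\pi\Phi^*\omega$ on $Y^\circ$.

\begin{lem}\label{lem_cross}
On $Y^\circ$ the function $\Lambda$ is locally Lipschitz, and
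$$\lambda\asymp\max_I\lambda_I,\qquad1\leq\Lambda\leq1+2L,\qquad\abs{\nabla\log\Lambda}\leq Cm\ \text{ a.e.},\qquad\Delta\log h\leq Cm^2.$$
\end{lem}

\begin{proof}
Order $I$ so that $\abs{b_i-b_j}\leq\abs{b_j-b_k}\leq\abs{b_i-b_k}$. Then $\abs{g_I}=d_I^-/d_I^+$ and $\abs{1-g_I}=\abs{b_j-b_k}/d_I^+\in[1/2,1]$. By \eqref{eq_01} and its converse,
$$\lambda_I\asymp \frac{d_I^+}{1+\log(d_I^+/d_I^-)}.$$
The right-hand side is nondecreasing in $d_I^+$ and in $d_I^-$, so $\lambda_I\leq C\lambda$. Conversely, let $\abs{b_i-b_j}=d^+$. Among three points at mutual distances at least $d^-$, there is one, say $b_k$, at distance at least $d^-/2$ from both $b_i$ and $b_j$. For this triple, $\lambda_I\geq\lambda/C$.

Now fix a point of $Y^\circ$. Let $e=b_i-b_j$ be a side of length $d^+$ at that point, and let $\tilde e=b_k-b_l$ be any side. Exchanging $i$ and $j$ if necessary, we may assume that $\abs{b_k-b_i}\geq d^+/2$. Write
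$$u=\frac{\tilde e}{e}=\frac{b_k-b_l}{b_k-b_i}\cdot\frac{b_k-b_i}{b_i-b_j}.$$
Each factor is $\pm1$ or $\pm g_I$ for some $I$. Taking $\abs{\tilde e}=d^-$ shows that $\Lambda\leq1+2L$.

At our point the second factor has modulus in $[1/2,1]$. Also, \eqref{eq_01} gives $\abs{g_I'/g_I}\leq Cm(1+\abs{\log\abs{g_I}})$. Therefore
\begin{equation}\label{eq_u}
\abs{u'/u}\leq Cm\big(1+\log(1/\abs u)\big).
\end{equation}
The function $\Lambda$ is built from the smooth functions $\log\abs{b_i-b_j}$ by finitely many maxima and minima. So it is locally Lipschitz, and at almost every point its gradient is that of $-\log\abs u$, for some choice of sides with $\abs e=d^+$ and $\abs{\tilde e}=d^-$. Then \eqref{eq_u} gives $\abs{\nabla\Lambda}\leq Cm\Lambda$.

Finally, put $u_j=b_j/e=(b_j-b_q)/e$ for $j<q$. At our point $\abs{u_j}\leq1$ and $\sum\abs{u_j}^2\geq1/4$, while \eqref{eq_u} gives $\abs{u_j'}\leq Cm$. Hence$\Delta\log h\leq2\sum\abs{u_j'}^2/\sum\abs{u_j}^2\leq Cm^2$.
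\end{proof}

\subsection{Proof of Theorem \ref{thm_ineq}}
We proceed in five steps.

\medskip

{\em Extension.} Let $\varpi:\dd\to B\setminus Z$ be the universal covering. The functions $a_j\circ\varpi$, $j<q$, define a holomorphic motion of a finite subset of $\cc$, which fixes $0$ and $1$. By (M1) it extends to a holomorphic motion $H$ of $\cc$, with velocity $v$.

To each local inverse $s$ of $\varpi$ we associate the continuous $(1,0)$-form $\sigma_s\,dz$ on an open subset of $Y^\circ$, where
$$\sigma_s=f'-s'\,v(s,f).$$
It vanishes exactly where the graph of $f$ is tangent to a leaf.

\medskip

{\em Convolution.} The velocity need not be differentiable, or even Lipschitz. The next lemma is an infinitesimal form of the quasiregularity statement in \cite[\S2.2]{du}, and we prove it by the same smoothing.

\begin{lem}\label{lem_dbar}
Let $F$ be holomorphic on an open subset of $\dd$, and put $\xi(t)=F'(t)-v(t,F(t))$. Then the distribution $\partial_{\bar t}\xi$ is a function, and almost everywhere
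$$\abs{\partial_{\bar t}\xi}\leq\frac{\abs\xi}{1-\abs t^2}.$$
\end{lem}

\begin{proof}
Suppose first that $H$ is a smooth family of diffeomorphisms. Write a dot for $\partial_t$. Differentiating $\dot H=v(t,H)$ with respect to $\bar t$ gives $v_{\bar t}=-v_{\bar w}\bar v$. Hence
$$\partial_{\bar t}\xi=-v_{\bar t}-v_{\bar w}\overline{F'}=-v_{\bar w}\,\bar\xi .$$
Differentiating the same identity with respect to $\alpha$ and $\bar\alpha$ gives
$$\dot\mu=\frac{\dot H_{\bar\alpha}H_\alpha-H_{\bar\alpha}\dot H_\alpha}{H_\alpha^2}=v_{\bar w}\,\frac{\abs{H_\alpha}^2-\abs{H_{\bar\alpha}}^2}{H_\alpha^2}.$$
So $\abs{v_{\bar w}}=\abs{\dot\mu}/(1-\abs\mu^2)$. By the Schwarz--Pick lemma this is at most $1/(1-\abs t^2)$.

In general, let $\theta_\e$ be a standard mollifier in the variable $\alpha$, and put
$$\mu_t^\e=\big(\mathbf 1_{\{\abs\alpha<1/\e\}}\,\mu_t\big)*\theta_\e .$$
This coefficient is smooth, holomorphic in $t$, and bounded by $\abs t$. By (M3) it defines a smooth motion $H^\e$. By (M4), $H_t^\e\to H_t$ locally uniformly for each $t$.

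For $\abs t\leq r<1$ the maps $H^\e_t$ are normalized and uniformly quasiconformal, and they depend holomorphically on $t$. So the convergence is locally uniform in $(t,\alpha)$. It follows that the inverse maps and the derivatives $\dot H^\e$ also converge locally uniformly, and hence so do the velocities. The estimate for $\xi^\e$ does not depend on $\e$, so it passes to the weak limit.
\end{proof}

Since $\rho=2\abs{s'}/(1-\abs s^2)$, the lemma says that
\begin{equation}\label{eq_sigs}
\abs{\partial_{\bar z}\sigma_s}\leq\tfrac12\,\rho\abs{\sigma_s}.
\end{equation}

\medskip

{\em Averaging.} The form $\sigma_s\,dz$ depends on the branch $s$, but only by a bounded amount. Indeed,
$$g_I'=\sigma_s\,\partial_w\hat g_I+\big(\partial_z+s'v\,\partial_w\big)\hat g_I ,$$
and the last term is the derivative of $\hat g_I$ along the leaf through the point considered. This leaf is a graph over the whole of $\dd$ and meets no target. So $\hat g_I$ maps it into $\cc\setminus\{0,1\}$. Setting $\tau_I=g_I'/\partial_w\hat g_I$, the Schwarz lemma gives
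\begin{equation}\label{eq_tau}
\lambda_I\abs{\sigma_s-\tau_I}\leq\rho .
\end{equation}
Note that $\tau_I$ does not depend on $s$, and that $\max_I\lambda_I\abs{\tau_I}=m$.

Let $P\subset\dd$ be a Dirichlet fundamental domain for $\varpi$. Let $\theta\geq0$ be smooth, compactly supported and constant near $0$, normalized so that $\theta(\dist(0,\cdot))$ has integral 1 for the hyperbolic area $dA$. Put
$$\chi(t)=\int_P\theta\big(\dist(t,t')\big)\,dA(t'),\qquad\chi_s=\chi\circ s .$$
As $s$ runs over the local inverses of $\varpi$, the family $(\chi_s)$ is locally finite, $\sum_s\chi_s=1$, and $\sum_s\abs{\nabla\chi_s}\leq C\rho$. Hence
$$\sigma=\sum_s\chi_s\sigma_s$$
defines a continuous form $\sigma\,dz$ on all of $Y^\circ$.

By convexity, $\sigma$ also satisfies \eqref{eq_tau}. With Lemma \ref{lem_cross}, this yields
\begin{equation}\label{eq_size}
\lambda\abs{\sigma_s-\sigma}\leq C\rho,\qquad\qquad\lambda\abs\sigma+\rho\asymp m+\rho .
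\end{equation}
We have $\partial_{\bar z}\sigma=\sum_s\chi_s\partial_{\bar z}\sigma_s+\sum_s(\sigma_s-\sigma)\partial_{\bar z}\chi_s$. So \eqref{eq_sigs} and \eqref{eq_size} give
\begin{equation}\label{eq_dbar}
\abs{\partial_{\bar z}\sigma}\leq C\rho\,\big(\abs\sigma+\rho/\lambda\big).
\end{equation}
In particular $\partial_{\bar z}\sigma$ is locally bounded, so $\sigma\in W^{1,2}_{loc}(Y^\circ)$.

\medskip

{\em Truncation.} The zeros of $\sigma$, unlike those of $\sigma_s$, may have negative index. We bound their contribution by cutting off the angular form of $\sigma$, as in the usual construction of a Thom form.

Put $\ell=\log(\lambda\abs\sigma/\rho)$. Where $\sigma\neq0$, put
$$\kappa=d\arg\sigma-d^c\log\abs\sigma,\qquad\text{so that}\quad\abs\kappa=2\abs{\partial_{\bar z}\sigma/\sigma}.$$
Neither $\ell$ nor $\kappa$ depends on the coordinate. From \eqref{eq_dbar} we get
\begin{equation}\label{eq_fast}
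\abs\kappa\leq C\rho\qquad\text{on }\{\ell\geq0\}.
\end{equation}
On $\{\ell\leq1\}$ we have $m\leq C\rho$, by \eqref{eq_size}. So Lemma \ref{lem_cross} gives
\begin{equation}\label{eq_slow}
\abs{\nabla\log\Lambda}\leq C\rho\quad\text{and}\quad\Delta\log h\leq C\rho^2\qquad\text{on }\{\ell\leq1\}.
\end{equation}

Fix a smooth convex function $\Psi$ with $\Psi=0$ on $(-\infty,0]$ and $\Psi'=1$ on $[1,\infty)$. Consider the form
$$\vartheta=\Psi'(\ell)\,\big(d\arg\sigma+d^c\log(h/\rho)\big)=\Psi'(\ell)\,\big(d^c\ell+\kappa+d^c\log\Lambda\big).$$
It is defined on all of $Y^\circ$ and vanishes near the zeros of $\sigma$. We can write $\vartheta=d^cU+\beta$, with
$$U=\Psi(\ell)+\log\Lambda,\qquad\beta=\Psi'(\ell)\,\kappa-\big(1-\Psi'(\ell)\big)\,d^c\log\Lambda .$$
By \eqref{eq_fast} and \eqref{eq_slow}, $\abs\beta\leq C\rho$. By \eqref{eq_size},
\begin{equation}\label{eq_U}
\abs{U-\log^+(m/\rho)-\log\Lambda}\leq C .
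\end{equation}
Together with $1\leq\Lambda\leq1+2L$, this proves \eqref{eq_bounds}.

We now differentiate the first expression for $\vartheta$. The rule $d(u_1\,du_2)=du_1\wedge du_2$ holds for functions in $W^{1,2}_{loc}$, and $\Delta\log\rho=\rho^2$. Therefore
$$d\vartheta=\Psi''(\ell)\,d\ell\wedge\big(d^c\ell+\kappa+d^c\log\Lambda\big)+\Psi'(\ell)\,\big(\Delta\log h-\rho^2\big)\,dx\wedge dy .$$
Where $\Psi''(\ell)\neq0$, both \eqref{eq_fast} and \eqref{eq_slow} apply. So the density of the first term is at least
$$\Psi''(\ell)\big(\abs{\nabla\ell}^2-C\rho\abs{\nabla\ell}\big)\geq-C\rho^2.$$
By \eqref{eq_slow}, the density of the second term is at least $\Delta\log h-C\rho^2$. We have proved that
\begin{equation}\label{eq_open}
2\pi\,\Phi^*\omega-C\,p^*\Omega\leq dd^cU+d\beta\qquad\text{on }Y^\circ.
\end{equation}

\medskip

{\em The missing points.} Let $y$ be a coordinate centred at a point $y_0\in Y\setminus Y^\circ$. Let $e\geq1$ be the local degree of $p$ at $y_0$, and put $t=\log(1/\abs y)$. We compute densities in the coordinate $y$.

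The $g_I$ are meromorphic at $y_0$, so $\Lambda=O(t)$. If $g_I(y_0)\in\{0,1,\infty\}$, then $\lambda_{01}(g_I)\abs{g_I'}$ is comparable to $1/(\abs y\,t)$ near $y_0$. This happens only when $y_0\in E\cup p^{-1}(Z)$. Otherwise $\lambda_{01}(g_I)\abs{g_I'}$ is identically zero or comparable to $\abs y^k$ for some $k\geq0$. On the other hand, $\rho$ is comparable to $1/(\abs y\,t)$ if $p(y_0)\in Z$, and to $\abs y^{e-1}$ if not. By \eqref{eq_U} we conclude that
$$U=\nu\,t+O(\log t),\qquad\text{with}\quad0\leq\nu\leq e-1+\mathbf 1_E(y_0).$$
This is where the points of $E$ come to be counted without multiplicity.

Put $U_0=U-\nu t$. On the punctured disc, \eqref{eq_open} holds with $U_0$ in place of $U$. Let $\eta$ be smooth, with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\eta_k=\eta(t/k)$. Since $U_0=O(\log t)$, as $k\to\infty$ we have
$$\int\abs{\nabla\eta_k}^2=O(1/k),\qquad\int\abs{U_0}\big(\abs{\Delta\eta_k}+\abs{\nabla\eta_k}\big)=O\big((\log k)/k\big).$$
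Moreover $p^*\Omega$ has finite mass near $y_0$, so $\beta\in L^2$ there, and $\Phi^*\omega$ is smooth across $y_0$.

Test the inequality against $\psi\eta_k$, where $\psi\geq0$ is a test function on the full disc. The terms containing derivatives of $\eta_k$ tend to zero. Hence the inequality for $U_0$ holds across $y_0$. Finally,
$$dd^cU_0=dd^cU+2\pi\nu\,\delta_{y_0},$$
and $\nu$ is at most the coefficient of $y_0$ in $[E]+R$. This proves \eqref{eq_main}. \hfill$\square$


\end{document}
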